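\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,tikz}

\theoremstyle{plain}\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fix}{\textsc{Fix}}\newcommand{\sym}{\textsc{Sym}}
\newcommand{\LL}{\textsc{LL}}\newcommand{\disc}{\operatorname{disc}}
\newcommand{\Mb}{\overline{M}}\newcommand{\join}{\vee}
\newcommand{\St}{\widetilde{\Sigma}}

\title{Restricting reflection arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  The hyperplanes of a reflection arrangement cut out a smaller
  arrangement on each of its flats.  We prove that the complex
  complement of this restriction is aspherical for every finite
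  complex reflection group and for every euclidean Coxeter group.  The
  first statement settles the problem studied by Amend, Deligne and
  R\"ohrle, and the second extends the theorem of Paolini and Salvetti
  to all flats.  Both follow from a combinatorial model built out of
  the factorizations of a Coxeter element with one distinguished
  elliptic factor.
\end{abstract}

\maketitle

Removing the hyperplanes of a reflection group from the complex space
on which it acts leaves an aspherical manifold.  This was proved by
Deligne for finite Coxeter groups \cite{Deligne}, completed by Bessis
for finite complex reflection groups \cite{Bessis}, and proved by
Paolini and Salvetti for euclidean Coxeter groups \cite{PS}.  A recent
preprint treats all Coxeter groups of finite rank \cite{OpenAI}.  The
complement, however, is only the largest piece in a partition of the
space.  Every intersection of hyperplanes carries a restricted
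arrangement, usually not a reflection arrangement, and the other
pieces are the complements of these restrictions.  We prove that all
of the pieces are aspherical when the group is a finite complex
reflection group or a euclidean Coxeter group
(Theorem~\ref{thm:main}).

For a finite Coxeter group the restrictions are simplicial and
Deligne's theorem applies to them.  For finite complex groups, Amend,
Deligne and R\"ohrle state the expected result, prove it for the
monomial groups, and leave open eight arrangements coming from three
exceptional groups \cite{ADR}.  In the euclidean case the restrictions
are the affine arrangements studied by Iyama and Wemyss \cite{IW},
which govern stability conditions for $3$-fold flops \cite{HW}.  When
the group is irreducible their chambers are simplices, but we know of
no affine version of Deligne's theorem that would apply to
them.\footnote{See \cite{Paolini} for a survey of the surrounding
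  problems.  Goldman and Huang use injective metrics to prove that a
  certain class of infinite affine arrangements is aspherical
  \cite{GH}.}

Our starting point is the description of minimal reflection
factorizations by Brady and McCammond \cite{BM}.  They show that a
factor with a fixed point is recorded by its fix-set, whose
codimension is its length, and that the lattice property fails only at
bowties formed by parallel subspaces, which can be filled in.  We use
the first idea to recognize a flat from a single factor of a Coxeter
element.  We use the second, in the form given to it by McCammond and
Sulway \cite{MS}, to contract the complex formed by the remaining
factors.

Several other ideas are borrowed.  The passage from points to
factorizations is by the Lyashko--Looijenga map \cite{Looijenga}, used
as in \cite{Bessis}.  Ripoll related it to the strata of the
discriminant \cite{Ripoll}, and the idea of studying an individual
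flat through this map is due to Douvropoulos \cite{Douvropoulos}.  Its
euclidean version uses the coordinates of Dubrovin and Zhang
\cite{DZ}.  Our models are versions of the ribbon groupoids of Garside
theory \cite{Godelle, DDGKM}, and we contract them by the method of
descending links \cite{Bestvina, CMW}.

The first two sections fix terminology and collect what we need about
intervals, and the third constructs the models.  The next two convert
points of the orbit space into factorizations.  The last two compare
the models with the strata and deduce the main result.

\section{Flats and strata}

We begin by reducing the problem to a short list of groups.

\begin{defn}[Flats]
  Let $W$ be a finite complex reflection group acting essentially on
  $V=\C^n$, or a euclidean Coxeter group acting on the
  complexification $V$ of euclidean $n$-space.  A \emph{flat} $X$ is a
  nonempty intersection of reflecting hyperplanes, with $V$ itself
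  allowed.  We write $X^\circ$ for the complement in $X$ of the
  hyperplanes that do not contain $X$.  The \emph{rank} of a point in
  $X^\circ$, and of its orbit, is the codimension of $X$.
\end{defn}

\begin{defn}[Strata]\label{def:strata}
  The stabilizer of a point in $X^\circ$ is generated by reflections
  and fixes $X$ pointwise.  The points of rank $k$ form a disjoint
  union of sets $X^\circ$, each open and closed in the union.  Thus
  the image of $X^\circ$ in $V/W$, called a \emph{stratum}, is a
  component of the set of orbits of rank $k$, and $X^\circ$ is a
  covering space of it.  One is aspherical iff the other is.
\end{defn}

\begin{defn}[Two cases]
  In the \emph{finite case} $W$ is finite, irreducible and generated
  by $n$ reflections, all of its reflections have order~$2$, and we
  set $N=n$.  In the \emph{euclidean case} $W$ has type $\widetilde
  D_n$ with $n\geq 4$ or type $\widetilde E_n$, and we set $N=n+1$.
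\end{defn}

\begin{prop}[Reduction]\label{prop:reduction}
  If every stratum is aspherical in the finite case, in the euclidean
  case and for the group $G_{31}$, then the same is true for every
  finite complex reflection group and every euclidean Coxeter group.
\end{prop}

\begin{proof}
  Restrictions of products are products, so assume that $W$ is
  irreducible.  Central arrangements of rank at most $2$ are
  aspherical.  By the Shephard--Todd classification, the remaining
  finite arrangements not on our list are those of the Shephard groups
  $G(d,1,n)$, $G_{25}$, $G_{26}$ and $G_{32}$.  Each of these has the
  same discriminant as a finite Coxeter group \cite{OS}.  In both
  kinds of group a point stabilizer is a product of Shephard and
  Coxeter groups, so the rank of an orbit is the multiplicity of the
  discriminant there.  The two groups therefore have the same strata.

  A restriction of the arrangement $x_i-x_j\in\Z$ of type $\widetilde
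  A_n$ is again of type $\widetilde A$, and it is aspherical by
  \cite{Okonek}.  The arrangement of type $\widetilde D_m$ is $x_i\pm
  x_j\in \Z$.  Setting two coordinates equal to $0$ gives $\widetilde
  B_{m-2}$, and setting two more equal to $\frac12$ gives $\widetilde
  C_{m-4}$.  Finally, the nonzero projections of the roots of $E_8$ to
  the orthogonal complement of a $D_4$ or an $E_6$ subsystem form a
  root system of type $F_4$ or $G_2$, so $\widetilde F_4$ and
  $\widetilde G_2$ are restrictions of $\widetilde E_8$.
\end{proof}

From now on $W$ belongs to one of the two cases unless we say
otherwise.

\section{Intervals and lattices}

This section recalls the interval below a Coxeter element and the
lattice that contains it, and proves two lemmas about them.

\begin{defn}[Intervals]
  A \emph{Coxeter element} $w$ is, in the finite case, a regular
  element with regular eigenvalue $\exp(\pm 2\pi i/h)$, where $h$ is
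  the largest degree.  In the euclidean case it is a product of the
  reflections in the walls of an alcove.  Let $\ell$ denote reflection
  length in $W$, so that $\ell(w)=N$.  A factorization is
  \emph{minimal} when the lengths of the factors add up to the length
  of the product.  The \emph{interval} $P=[1,w]$ consists of the
  factors of minimal factorizations of $w$, with $a\leq ab$ when $ab$
  is minimal.  An element is \emph{elliptic} when it fixes a point.
\end{defn}

\begin{prop}[Lengths and fix-sets]\label{prop:fix}
  In the euclidean case, the length of an elliptic element $u\in P$ is
  the codimension of $\fix(u)$.
\end{prop}

\begin{proof}
  The isometry $w$ is hyperbolic and its min-set is a line, so its
  length in the full isometry group is $n+1$ by Scherk's theorem
  \cite[Theorem~5.7]{BM}.  A minimal factorization of $w$ in $W$ is
  thus minimal in the full isometry group, and the same theorem
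  computes the length of $u$.
\end{proof}

The braid group acts on tuples of reflections by \emph{Hurwitz moves},
which replace consecutive entries $(a,b)$ by $(b,b^{-1}ab)$.  The next
result is in \cite[Section~7]{Bessis} in the finite case.  In the
euclidean case it follows from \cite{IS} and \cite[Section~3]{PS}, and
it is now known for all Coxeter groups \cite{Wegener}.

\begin{thm}[Hurwitz transitivity]\label{thm:hurwitz}
  For each $v\in P$, the Hurwitz action on the minimal reflection
  factorizations of $v$ is transitive.
\end{thm}

\begin{defn}[Garside groups]
  We use the following properties of a \emph{Garside group} $G$ with
  positive monoid $G^+$ and Garside element $w$, and we allow
  infinitely many atoms \cite{DDGKM, MS}.  The \emph{prefix order},
  where $x\leq y$ means $x^{-1}y\in G^+$, is a lattice order on $G$.
  It is preserved by left multiplication and by right multiplication
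  by $w^{\pm1}$.  The set $L=\{x \mid 1\leq x\leq w\}$ of
  \emph{simple} elements is closed under prefixes and suffixes, and
  $G^+$ is presented by $L$ and the relations $a\cdot b=ab$ with
  $a,b,ab\in L$.  Every element of $G^+$ has a largest simple suffix.
  Removing it repeatedly produces the \emph{normal form}, and a
  consecutive subword of a normal form is a normal form.
\end{defn}

In the finite case $P$ is a lattice and it is the set of simple
elements of a Garside group $G$ \cite[Section~8]{Bessis}.  There we
set $L=P$ and $A=G$.  In the euclidean case $P$ contains bowties, as
do the intervals of \cite[Theorem~9.6]{BM}, and it has to be enlarged.
The following statement summarizes the construction in
\cite[Sections~6--9]{MS}, which is also reviewed in \cite{PS}.  In our
types the horizontal root system has three components.

\begin{thm}[Lattice completions]\label{thm:ms}
  In the euclidean case, $P$ is an induced subposet of the lattice $L$
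  of simple elements of a Garside group $G$ with the following
  properties.
  \begin{enumerate}
  \item Minimal factorizations in $P$ hold in $G$, and $G$ maps to the
    isometry group by a homomorphism that is injective on $L$.  The
    length extends to a homomorphism $\ell\colon G\to\frac13\Z$.  The
    atoms are the reflections in $P$, of length $1$, and the
    \emph{factored translations}, of length $\frac23$.
  \item $L=P\cup P_F$, and every chain in $L$ lies in $P$ or in $P_F$.
    The group $F$ generated by $P_F$ is a product of three Artin
    groups of type $B$, and $P_F$ is the product of their lattices of
    dual simple elements.
  \item The homomorphism $\nu_j\colon F\to\Z$ that counts factored
    translations in the $j$-th coordinate takes the values $0$ and $1$
    on $P_F$.  An element of $P_F$ lies in $P$ iff $\nu_1$, $\nu_2$
    and $\nu_3$ agree on it.
  \item $G=A*_HF$, where $A$ is generated by $P$ and $H$ by $P\cap
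    P_F$.
  \item The elements of $P_F$ commute with translations along the axis
    of $w$, and the other elements of $P$ do not.
  \end{enumerate}
\end{thm}

Until the end of Section~\ref{sec:models} all products are taken in
$G$.  Let $L_k$ be the set of simple elements that are products of $k$
reflections.

\begin{lem}[Products and joins]\label{lem:join}
  If $u\in L_k$, $v\in L$ and $uv\in L$, then $v^{-1}uv\in L_k$ and
  $uv=u\join v$.
\end{lem}

\begin{proof}
  If $a$, $b$ and $ab$ are simple, then the chain $1\leq a\leq ab$
  lies in $P$ or in $P_F$.  Hurwitz moves are available in both, so
  $b^{-1}ab$ is simple and $b\leq ab$.  When $a$ is a reflection,
  $b^{-1}ab$ has length $1$ and is a reflection as well.  Moving $v$
  past the factors of $u$ proves the first assertion and shows that
  $u\join v\leq uv$.

  For the reverse inequality we use induction on $k$.  Write $u=ru'$
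  with $r$ a reflection and let $b=u'v=u'\join v$.  Since $u'\leq u$,
  we have $r\join b\leq u\join v$.  Now $b\leq r\join b\leq rb$ and
  $b^{-1}rb$ is an atom, so $r\join b$ is $b$ or $rb$.  The former
  would make $r^2$ a prefix of $rb$.  But $r^2$ is not simple, because
  it is nontrivial in $G$ and maps to the identity in $W$.  Thus
  $r\join b=rb=uv$.
\end{proof}

A positive element of $A$ need not have a largest suffix in $P$.  The
next lemma provides a substitute.

\begin{lem}[Suffixes]\label{lem:suffix}
  We have $L\cap A=P$.  For each nontrivial $y\in A\cap G^+$, the
  poset of nontrivial suffixes of $y$ that lie in $P$ is contractible.
\end{lem}

\begin{proof}
  In the finite case this poset has a maximum, so consider the
  euclidean case.  The $\nu_j$ agree on $H=A\cap F$, which proves the
  first assertion.  Some positive power of $w$ is a translation along
  its axis.  Conjugation by this power permutes $L$ with fixed set
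  $P_F$, and it preserves normal forms.  Consequently an element of
  $G^+$ lies in $F$ iff all the factors of its normal form lie in
  $P_F$.

  Consider the maximal runs of factors from $P_F$ in the normal form
  of $y$.  We claim that the product of each run lies in $H$.  If not,
  cut the normal form at both ends of every run whose product is in
  $F\setminus H$.  Each of the other nonempty pieces has its product
  in $A$.  It also contains a factor outside $P_F$, so this product is
  not in $H$.  We have written $y$ as a reduced word in $A*_HF$ with a
  letter in $F\setminus H$, which contradicts $y\in A$.

  Let $d$ be the last factor of $y$.  If $d\in P$ then it is the
  maximum of our poset.  Otherwise $d=(d_1,d_2,d_3)\in P_F$, with
  $\nu_i(d)=1$ and $\nu_j(d)=0$ for some $i$ and $j$.  By the claim,
  $\nu_j$ is positive on the final run, so the $j$-th coordinate of
  this run is nontrivial.  An atom in that coordinate is then a suffix
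  of $y$, and hence $d_j\neq 1$.  All suffixes of $d$ lie in $P_F$,
  and since $\nu_j(d)=0$ those in $P$ are the ones on which every
  $\nu_i$ vanishes.  For such a suffix $v$, let $v'$ be the result of
  replacing its $j$-th coordinate by $d_j$.  The map $v\mapsto v'$
  preserves our poset and its order, and both $v$ and $d_j$ are
  suffixes of $v'$.  The identity is thus homotopic to a constant map.
\end{proof}

\section{Model complexes}\label{sec:models}

We now attach a contractible complex to each elliptic element of $P$.

\begin{defn}[Periodic posets]
  A \emph{periodic poset} is a nonempty subset $R\subset G$ with an
  order automorphism $\varphi$ such that $x\leq\varphi x$ for all
  $x\in R$, and such that for all $x,y\in R$ we have $y\leq\varphi^mx$
  when $m$ is large.  The simplices of the complex $K(R,\varphi)$ are
  the chains $x_0<\cdots<x_r$ in $R$ with $x_r\leq\varphi x_0$.  For
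  $b<x$ in $R$ let
  \[ D(b,x)=\{y\in R \mid b\leq y \text{ and } \varphi^{-1}x\leq y<x\}. \]
\end{defn}

\begin{lem}[Descending links]\label{lem:morse}
  If every $D(b,x)$ is contractible, then so is $K(R,\varphi)$.  This
  hypothesis holds when $R$ is closed under joins.
\end{lem}

\begin{proof}
  Every finite subcomplex lies in the full subcomplex on the vertices
  $x\geq b$, for some $b\in R$.  Build this subcomplex from $b$ by
  adding vertices in order of length.  Vertices of equal length are
  not adjacent, and $x$ is attached by coning off the order complex of
  $D(b,x)$.  This proves the first assertion.  When $R$ is closed
  under joins, $b\join\varphi^{-1}x$ is the minimum of $D(b,x)$ unless
  it equals $x$.  In that event, repeated substitution gives
  $x=b\join\varphi^{-m}x$ for all $m$, and so $x=b$.
\end{proof}

\begin{defn}[Ribbons]\label{def:ribbon}
  Fix an elliptic element $u\in P$ of length $k$ and write
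  $u_x=x^{-1}ux$ for $x\in G$.  Form a graph on the elements $x$ with
  $u_x\in L_k$ by joining $x$ to $xv$ whenever $v$ and $u_xv$ are
  simple.  This makes sense by Lemma~\ref{lem:join}.  Let $R_L$ be the
  component containing $1$, and let $R$ be the component containing
  $1$ when only the edges with $v\in P$ are used.  For $x\in R$ the
  element $u_x$ lies in $L\cap A=P$ and is elliptic.  Finally, let
  \[ \Delta x = x\,(u_x^{-1}w)=u^{-1}xw. \]
  This is an order automorphism of $G$ that preserves $R$ and $R_L$,
  and the edges leaving $x$ end at elements between $x$ and $\Delta
  x$.  Induction along a path shows that $(R,\Delta)$ and
  $(R_L,\Delta)$ are periodic posets.  We call $K(R,\Delta)$ the
  \emph{model complex} of $u$.
\end{defn}

\begin{lem}[Convexity]\label{lem:convex}
  Let $x\leq x'$ be elements of $R_L$.  Then every element of $G$
  between them lies in $R_L$, and if $x^{-1}x'$ is simple then
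  $x'\leq\Delta x$.  Moreover, $R_L$ is closed under joins.
\end{lem}

\begin{proof}
  Each $v\in L$ defines a partial map of $L_k$, where $a\cdot
  v=v^{-1}av$ is defined when $av\in L$.  Suppose that $v$, $v'$ and
  $vv'$ are simple, and let $a'=v^{-1}av$.  If $a\cdot(vv')$ is
  defined, then $av$ and $a'v'$ are a prefix and a suffix of
  $avv'=va'v'$, so $(a\cdot v)\cdot v'$ is defined.  Conversely, if
  the latter is defined, then $a'$ and $v'$ are both prefixes of
  $v^{-1}w$.  By Lemma~\ref{lem:join} so is $a'v'$, and $avv'$ is
  simple.  The partial maps thus satisfy the defining relations of
  $G^+$ and extend to an action of $G^+$ by partial maps.

  In particular, when an element of $G^+$ is defined at $u_x$, so are
  its prefixes.  The element $x^{-1}\Delta^mx$ is defined at $u_x$,
  and for large $m$ it has $x^{-1}x'$ as a prefix.  The first two
  assertions follow.  For the last, the join of $x$ and $y$ lies
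  between $x$ and some $\Delta^mx$.
\end{proof}

\begin{prop}[Contractible models]\label{prop:model}
  Every model complex is contractible.
\end{prop}

\begin{proof}
  Let $b<x$ in $R$.  For $y\in D(b,x)$, the element $y^{-1}x$ is a
  nontrivial suffix of $b^{-1}x$ in $L\cap A=P$.  Conversely, let
  $v\in P$ be such a suffix and set $y=xv^{-1}$.  By
  Lemma~\ref{lem:convex}, $y\in R_L$ and $x\leq\Delta y$.  Thus $y$ is
  joined to $x$ by an edge with label in $P$, and $y\in D(b,x)$.  This
  bijection reverses order, so Lemmas~\ref{lem:suffix}
  and~\ref{lem:morse} apply.
\end{proof}

\section{Discriminants}

Next we turn each orbit into a configuration of $N$ points in the
plane.  In the euclidean case this requires one extra coordinate.

\begin{defn}[Finite discriminants]
  In the finite case, basic invariants identify $V/W$ with $\C^n$, and
  the equation $D$ of the discriminant is monic of degree $n$ in the
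  invariant $z_*$ of degree $h$ \cite[Section~2]{Bessis}.  We set
  $M=\Mb=V/W$ and let $q$ be the constant function $1$.
\end{defn}

\begin{defn}[Weights]
  In the euclidean case write $W=\Lambda\rtimes W_0$, where $\Lambda$
  is the root lattice and the hyperplanes are $\langle
  \alpha,x\rangle\in\Z$.  The diagram of $W_0$ has a branch node $*$
  and three arms, with nodes $(j,1),\ldots,(j,p_j-1)$ numbered from
  the tip.  Let $\omega_i$ be the fundamental weights, let
  $\omega=\omega_*$ and let $d_i=\langle\omega_i,\omega\rangle$.  With
  the conventions $\omega_{j,0}=0$ and $\omega_{j,p_j}=\omega$, set
  $\epsilon_{j,a}=\omega_{j,a}-\omega_{j,a-1}$ for $1\leq a\leq p_j$.
  The stabilizer $W_1$ of $\omega$ in $W_0$ is a product of three
  symmetric groups that permute these three lists.  In particular
  $d_{j,a}=ad_*/p_j$, so $0<d_i<d_*$ for $i\neq *$.  We write $W'$ for
  $\Lambda\rtimes W_1$.
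\end{defn}

\begin{defn}[Euclidean discriminants]
  For a weight $\mu$ let $e^\mu(x)=\exp(2\pi i\langle\mu,x\rangle)$,
  and let $y_i$ be the sum of the $e^\mu$ over the orbit
  $W_0\omega_i$.  The $y_i$ identify $V/W$ with $\C^n$.  An invariant
  whose exponents are at most $\mu$ in the dominance order involves
  only monomials $\prod y_i^{m_i}$ with $\sum m_i\omega_i\leq\mu$
  \cite[Chapter~VI, \S3]{Bourbaki}.  Let $M=V/W\times\C$, with last
  coordinate $\tau$.  Following \cite{DZ}, we write $q^d=\exp(2\pi
  i\,d\tau)$ and $z_i=q^{d_i}y_i$.  Then $M$ is the infinite cyclic
  cover of the complement of the divisor $q=0$ in the space
  $\Mb=\C^{n+1}$ with coordinates $(z,q)$.  In terms of
  $\xi=x+\tau\omega$,
  \begin{equation}\label{eq:z}
    z_i=\sum_{\mu\in W_0\omega_i}
    q^{\langle\omega_i-\mu,\omega\rangle}e^\mu(\xi).
  \end{equation}
  The square of the Weyl denominator is a reduced equation for the
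  discriminant.  Multiplying it by $q^{\langle2\rho,\omega\rangle}$,
  where $\rho=\sum\omega_i$, gives
  \begin{equation}\label{eq:D}
    D=e^{2\rho}(\xi)\prod_{\alpha>0}
    \bigl(1-q^{\langle\alpha,\omega\rangle}e^{-\alpha}(\xi)\bigr)^2 .
  \end{equation}
  By the statement about dominance, $D$ is a polynomial in $(z,q)$.
  It is homogeneous when $z_i$ has weight $d_i$ and $q$ has weight
  $1$.
\end{defn}

On the divisor everything is described by the three polynomials
\[ f_j(T)=T^{p_j}+z_{j,1}T^{p_j-1}+\cdots+z_{j,p_j-1}T+z_*. \]

\begin{lem}[The divisor]\label{lem:divisor}
  In the euclidean case,
  \[ D(z,0)=z_*^2\,\disc(f_1)\disc(f_2)\disc(f_3), \]
  and $D$ has degree $N$ in $z_*$ with constant leading coefficient.
  The map $V/W'\times\C\to\Mb$ defined by \eqref{eq:z} identifies
  $V/W'\times\{0\}$ with the set where $q=0$ and $z_*\neq0$, and it is
  a local isomorphism along this set.  Near this set, the hyperplanes
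  of $W$ through $x$ are the hyperplanes of $W'$ through $\xi$.
\end{lem}

\begin{proof}
  Let $T_{j,a}=e^{\epsilon_{j,a}}(\xi)$.  These functions identify
  $V/\Lambda$ with the set of triples of lists of nonzero numbers
  having a common product $e^\omega(\xi)$.  At $q=0$ only the
  $W_1$-orbit of $\omega_i$ contributes to \eqref{eq:z}, so
  $f_j=\prod_a(T+T_{j,a})$.  This gives the identification, and the
  inverse function theorem gives the local isomorphism.  The factors
  of \eqref{eq:D} with $\langle\alpha,\omega\rangle>0$ equal $1$ at
  $q=0$, which proves the last assertion.  The other factors,
  multiplied by $e^{2\rho-2\omega}$, give the three discriminants.
  Thus $D(z,0)$ contains a nonzero multiple of the power of $z_*$ with
  exponent $2+\sum(p_j-1)=N$, and homogeneity does the rest.
\end{proof}

\begin{defn}[Punctures]
  In either case, for $p$ in $M$ or $\Mb$, let $p+\lambda$ be the
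  point obtained by adding $\lambda\in\C$ to $z_*$.  The
  \emph{punctures} of $p$ are the $N$ solutions of $D(p+\lambda)=0$,
  counted with multiplicity.  They define the \emph{Lyashko--Looijenga
  map} $\LL$ from $\Mb$, and hence from $M$, to $\sym^N(\C)$.  When
  $q=0$ the punctures are $-z_*$, taken twice, and the negatives of
  the critical values of the $f_j$.  Since $D$ is reduced, the points
  with distinct punctures are dense.
\end{defn}

\begin{lem}[Distinct punctures]\label{lem:etale}
  In the euclidean case, $\LL$ is a local isomorphism at every point
  with distinct punctures.
\end{lem}

\begin{proof}
  Such a point has $q\neq0$, so we can use the coordinates $(y,\tau)$.
  The punctures are $q^{d_*}(t_a-y_*)$, where $t_1,\ldots,t_N$ are the
  zeros of the discriminant as a polynomial in $y_*$.  These are
  functions of the other $y_i$.  Let $c_a\in\C^n$ be the coordinate
  vector of $dy_*-dt_a$.  Up to elementary operations the rows of the
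  Jacobian are the vectors $(c_a,t_a)$.

  Consider the matrix $g$ with entries $\langle dy_i,dy_j\rangle$.
  Its rows are the images of invariant vector fields, which are
  tangent to the discriminant, and it is invertible off the
  discriminant.  The monomials in its $(i,j)$ entry have weight at
  most $d_i+d_j$.  As a function of $t=y_*$ it therefore has the form
  $g(t)=g_0+tg_1+\kappa t^2e_*e_*^T$, where $e_*$ is the coordinate
  vector of the branch node.  Tangency says that $g(t_a)c_a=0$.  Hence
  $(c_a,t_a)$ is in the kernel, at $t=t_a$, of the linear pencil
  \[ \begin{pmatrix} g_0+tg_1 & \kappa t e_*\\ te_*^T & -1\end{pmatrix}, \]
  whose determinant $-\det g(t)$ is not identically zero.  Multiplying
  by the inverse of one invertible member of the pencil turns the
  vectors $(c_a,t_a)$ into eigenvectors of a single matrix with
  distinct eigenvalues.  They are thus linearly independent.
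\end{proof}

\section{Labels}

In this section the punctures are labeled by elements of $W$.  The
goal is to show that prescribing labels cuts out contractible pieces
of the strata (Proposition~\ref{prop:blocks}).

\begin{defn}[Labels]
  The complement of $D=0$ in $M$ has a regular cover with group $W$,
  namely $V^\circ$ or $V^\circ\times\C$.  The set $B\subset M$ of
  points whose punctures all have negative real part is a bundle of
  half-planes over $\C^{N-1}$.  Fix a lift of it to this cover.  A
  loop $\gamma$ in $\C$ that avoids the punctures of $p\in M$ and is
  based at a large positive number gives a loop $p+\gamma$ based in
  $B$.  Its monodromy in $W$ is the \emph{label} of $\gamma$.  Labels
  are multiplicative and locally constant in $p$.  In particular, the
  label $w$ of a large clockwise circle does not depend on $p$.  When
  the punctures lie in disjoint discs, a \emph{distinguished system}
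  is a sequence of clockwise loops, one around each disc, with
  noncrossing tails and with the large circle as their product.
\end{defn}

\begin{thm}[Points and factorizations]\label{thm:labels}
  In both cases the following hold.
  \begin{enumerate}
  \item The label $w$ is a Coxeter element.
  \item The multiplicity of $0$ as a puncture of $p\in M$ is the rank
    of $p$.
  \item The map $\LL\colon\Mb\to\sym^N(\C)$ is finite, and it is
    unramified over configurations of distinct points.
  \item For a configuration of distinct points, the labels of a
    distinguished system give a bijection from its preimage in $M$ to
    the minimal reflection factorizations of $w$.
  \end{enumerate}
\end{thm}

In the finite case this is due to Bessis
\cite[Sections~5--7]{Bessis}; see also \cite{Douvropoulos}.  The
orientation of the loops does not matter, since inversion reverses
factorizations.  We prove the euclidean case in
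Lemmas~\ref{lem:circle}, \ref{lem:mult} and~\ref{lem:bijection}.  A
count of exceptional collections that corresponds to (4) appears in
\cite{OST}, but we do not use it.

\begin{rem}[Labels near the divisor]\label{rem:near}
  Points $\bar p$ with $q=0$ have labels in $W'$, defined in the same
  way from the cover $V\to V/W'$.  The linear part of such a label is
  the permutation of the roots of the polynomials $f_j+\lambda$, and
  the label changes the function $\langle\omega,\cdot\rangle$ by the
  winding number of the loop around $-z_*$.  By
  Lemma~\ref{lem:divisor}, a lift $\xi$ of the base region in the
  divisor extends to a lift $x=\xi-\tau\omega$ of the nearby part of
  $B$.  This part can be taken to be connected, and we choose the lift
  of $B$ to agree with it.  Since $W_1$ fixes $\omega$, a loop that
  avoids the punctures of $\bar p$ then has the same label at $\bar p$
  as at every $p\in M$ whose image is close enough to $\bar p$.
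\end{rem}

\begin{lem}[The large circle]\label{lem:circle}
  In the euclidean case, $w$ is a Coxeter element and it has a minimal
  reflection factorization whose last two factors are parallel.
\end{lem}

\begin{proof}
  By Remark~\ref{rem:near}, $w=c_1t_\mu$, where $c_1\in W_1$ is a
  product of three long cycles and $t_\mu$ is the translation by some
  $\mu\in\Lambda$ with $\langle\mu,\omega\rangle=-1$.  We are free to
  conjugate by symmetries of the arrangement.  Using $W_1$, we arrange
  that $c=c_1s_*$ is a bipartite Coxeter element of $W_0$, where $s_*$
  is the reflection with root $\alpha_*$.  The map $1-c_1^{-1}$ sends
  the weight lattice onto the root lattice $\Lambda\cap\omega^\perp$
  of $W_1$.  Conjugating by the translation by a weight, we can
  therefore arrange that $\mu=-\alpha_*$.  Then $w=c_1s_*r=cr$, where
  $r$ is the reflection in $\langle\alpha_*,x\rangle=1$.

  Some power of $c$ sends $\alpha_*$ to $\pm\tilde\alpha$, where
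  $\tilde\alpha$ is the highest root \cite{Steinberg}.  (This can also
  be checked directly: applying the two halves of $c$ alternately to
  $\alpha_*$ raises it to $\tilde\alpha$.)  Thus $w$ is conjugate to
  $cr'$, with $r'$ the reflection in
  $\langle\tilde\alpha,x\rangle=\pm1$.  This is a product of the
  reflections in the walls of the fundamental alcove or of its
  negative.  The factorization $c_1s_*r$ has $N$ reflections, which
  proves the second assertion.
\end{proof}

\begin{lem}[Multiplicities]\label{lem:mult}
  Parts (2) and (3) of Theorem~\ref{thm:labels} hold in the euclidean
  case.
\end{lem}

\begin{proof}
  Let $p$ have rank $k$ and let $0$ have multiplicity $m$.  Near $p$
  the discriminant is that of the stabilizer.  For an irreducible
  finite Coxeter group of rank $k'$ the discriminant has degree $k'h'$
  and the basic invariants have degree at most $h'$, so it vanishes to
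  order at least $k'$.  Hence $m\geq k$.  In particular, a small loop
  around a simple puncture is a meridian and its label is a
  reflection.

  Now perturb $p$ so that its punctures are distinct.  This shows that
  the label $u$ of a small loop around $0$ is a product of $m$
  consecutive factors in a factorization of $w$ into $N$ reflections.
  Thus $u\in P$ and $\ell(u)=m$.  But $u$ lies in a conjugate of the
  stabilizer, so it fixes a flat of codimension $k$.  By
  Proposition~\ref{prop:fix}, $m\leq k$.

  The map $\LL$ is weighted homogeneous with positive weights, so it
  is finite provided that only the origin has all of its punctures at
  $0$.  Such a point has $q=0$, because no orbit has rank $N$.  Then
  $z_*=0$ and every critical value of $f_j$ vanishes.  This forces
  $f_j$ to have a single root, and so $f_j=T^{p_j}$.
  Lemma~\ref{lem:etale} completes the proof.
\end{proof}

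\begin{defn}[Boxes]
  Let $\Omega_0,\ldots,\Omega_r$ be disjoint open subsets of $\C$,
  each conformally a disc with a chosen center, and let
  $m_0+\cdots+m_r=N$.  The \emph{box} $O$ consists of the
  configurations with $m_i$ points in $\Omega_i$, and its
  \emph{center} has all of these points at the centers.  Multiplying
  by $t\in[0,1]$ in the disc coordinates defines a contraction $h_t$
  of $O$ to its center.
\end{defn}

\begin{lem}[Contracting boxes]\label{lem:box}
  Let $Y$ be a component of the preimage of a box in $\Mb$.  Then
  $h_t$ lifts uniquely to a contraction $H_t$ of $Y$ with $H_1$ the
  identity and $H_0$ a constant $\bar p$, called the \emph{center} of
  $Y$.  For $t>0$, $H_t$ preserves the divisor $q=0$ and its
  complement.
\end{lem}

\begin{proof}
  Let $O'\subset O$ be the configurations of distinct points.  Its
  preimage $Y'\subset Y$ is the complement of a hypersurface, so it is
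  connected and dense, and it covers $O'$.  For $t>0$ the homotopy
  $h_t$ preserves $O'$ and thus lifts to $Y'$.  The lifts are
  holomorphic and, because $\LL$ is proper, they are locally bounded
  on $Y$ uniformly in $t$.  They extend to $Y$ by Riemann's extension
  theorem and depend continuously on $t$ by Montel's theorem.

  The inclusion of $h_t(O')$ in $O'$ is a homotopy equivalence, so the
  part of $Y$ over $h_t(O)$ is connected.  Since $\LL$ is finite,
  these sets shrink to a single point as $t\to0$, and this defines
  $H_0$.  Finally, the function $(q\circ H_t)/q$ on $Y'$ is homotopic
  to $1$ through functions without zeros, so it has a logarithm.  As a
  meromorphic function on $Y$ it therefore has neither zeros nor
  poles.
\end{proof}

\begin{lem}[Recovering points]\label{lem:bijection}
  Part (4) of Theorem~\ref{thm:labels} holds in the euclidean case.
\end{lem}

\begin{proof}
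  Over the configurations of distinct points $M$ is a covering space,
  and the monodromy of a braid changes the labels by Hurwitz moves.
  Surjectivity follows from Theorem~\ref{thm:hurwitz}.  Suppose that
  $p$ and $p'$ have the same punctures and the same labels
  $(r_1,\ldots,r_N)$.  After applying a braid we may assume that
  $r_{N-1}$ and $r_N$ are parallel.  Choose a box, compatible with the
  loops, that has the last two punctures in one disc and each of the
  others in a disc of its own.  Let $\bar p$ and $\bar p'$ be the
  centers of the components containing the images of $p$ and $p'$.
  The label of a single puncture of a point in $M$ is elliptic, while
  $r_{N-1}r_N$ is a nontrivial translation.  Thus both centers have
  $q=0$, and their only double puncture is $-z_*$.

  We claim that $\bar p=\bar p'$.  By Remark~\ref{rem:near}, the
  branched covers $-f_j$ and $-f_j'$ of the $\lambda$-plane have the
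  same critical values and the same monodromy, where the sheets are
  numbered by the functions $-T_{j,a}$ at the basepoint.  The
  isomorphism between them that respects this numbering is an affine
  map $T\mapsto\beta T+\beta'$.  The limit of
  $T_{j,a}/\lambda^{1/p_j}$ as $\lambda\to+\infty$ is a root of unity
  that varies continuously over the divisor, so it is constant and
  $\beta=1$.  The translation $r_{N-1}r_N$ records the winding numbers
  of the $T_{j,a}$ along the loop around $-z_*$.  It thus determines
  which preimage of the regular value $-z_*$ is the point $T=0$.
  Hence $\beta'=0$ and $f_j=f_j'$, which proves the claim.

  The common component meets the divisor $q=0$, so its preimage in $M$
  is connected.  Thus $p'$ is obtained from $p$ by a power of the half
  twist of the last two punctures.  No nonzero power of a Hurwitz move
  fixes a pair of distinct parallel reflections, and so $p=p'$.
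\end{proof}

\begin{prop}[Contractible pieces]\label{prop:blocks}
  Fix a box in which $\Omega_0$ has center $0$ and a distinguished
  system for its discs.  Let $w=uv_1\cdots v_r$ be a minimal
  factorization with lengths $m_0,\ldots,m_r$ and with $u$ elliptic.
  Let $Z$ be the set of points in $M$ that lie over the box, have
  these labels, and have all of their punctures in $\Omega_0$ at $0$.
  Then $Z$ is nonempty and weakly contractible.
\end{prop}

\begin{proof}
  The components of the preimage of the box in $M$ correspond to the
  orbits, on a fiber with distinct punctures, of the product of the
  braid groups of the discs.  By Theorems~\ref{thm:labels}
  and~\ref{thm:hurwitz}, exactly one component $\widetilde Y$ has the
  given labels.  Let $Y\subset\Mb$ be the component containing its
  image and let $\bar p$ be the center of $Y$.  The contraction $H_t$
  preserves the condition that the punctures in $\Omega_0$ are at $0$.
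  If $q(\bar p)\neq0$, as always happens in the finite case, then $Y$
  misses the divisor.  Thus $\widetilde Y$ is a copy of $Y$ and $H_t$
  contracts $Z$.

  Suppose that $q(\bar p)=0$, so that $\widetilde Y$ is the full
  preimage of $Y$.  The loop around $\Omega_0$ does not wind around
  $-z_*(\bar p)$, since otherwise $u$ would shift
  $\langle\omega,\cdot\rangle$ and have no fixed point.  In particular
  $z_*(\bar p)\neq0$ and Lemma~\ref{lem:divisor} applies near $\bar
  p$.  The multiplicity $m_0$ is the number of critical points of the
  $f_j$ with critical value $0$, which is the rank of the
  corresponding point $\xi$ for the group $W'$.  By
  Theorem~\ref{thm:labels}(2), the image of $Z$ near $\bar p$ is
  therefore the product of a ball in the flat through $\xi$ and a
  punctured disc in the coordinate $q$.  The preimage of this product
  in $Z$ is contractible.  For $t>0$ the homotopy $H_t$ lifts to $Z$,
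  and for small $t$ it moves any given compact subset into this
  preimage.
\end{proof}

\section{Models for strata}

Let $\Sigma_k$ be the set of points of rank $k$ in $M$.  Its
components are the strata, multiplied by $\C$ in the euclidean case.
Its points have exactly $k$ punctures at the origin, and we cover it
by recording the rays from the origin that miss the other punctures.

\begin{defn}[Rays]\label{def:rays}
  An angle $\theta\in\R$ is \emph{clear} for $p\in\Sigma_k$ when no
  nonzero puncture has argument $\theta$.  Choose a large circle and a
  small circle with all the nonzero punctures between them.  For a
  clear angle, the path $b_\theta$ starts at the basepoint, follows
  the large circle through the angle $\theta$, runs in along the ray,
  and follows the small circle through the angle $-\theta$.  See
  Figure~\ref{fig:rays}.  With $\sigma$ the small clockwise circle,
  let $u_\theta$ be the label of $b_\theta\sigma b_\theta^{-1}$ and
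  let $v_{\theta,\theta'}$ be the label of $b_\theta
  b_{\theta'}^{-1}$.  Directly from the paths we have
  \[ u_{\theta'}=v_{\theta,\theta'}^{-1}u_\theta v_{\theta,\theta'},\qquad
  v_{\theta,\theta'}v_{\theta',\theta''}=v_{\theta,\theta''},\qquad
  u_\theta v_{\theta,\theta+2\pi}=w. \]
  For clear angles $\theta_0<\cdots<\theta_r<\theta_0+2\pi$, the loops
  around the origin and the $r+1$ sectors form a distinguished system.
  Their labels give a minimal factorization
  \begin{equation}\label{eq:fact}
    w=u_{\theta_0}\,v_{\theta_0,\theta_1}\cdots
    v_{\theta_{r-1},\theta_r}\,v_{\theta_r,\theta_0+2\pi}
  \end{equation}
  in which the length of a factor is the number of punctures enclosed
  and $u_{\theta_0}$ is elliptic.  The three identities therefore hold
  in $G$ whenever $\theta\leq\theta'\leq\theta''\leq\theta+2\pi$.
\end{defn}

\begin{figure}
  \begin{tikzpicture}
    \draw[dotted] (0,0) circle (2);
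    \draw[dotted] (0,0) circle (.4);
    \draw[dashed] (135:.4)--(135:2);
    \draw[thick,->] (2,0) arc (0:60:2) -- (60:.4) arc (60:0:.4);
    \fill (0,0) circle (.9mm);
    \foreach \a/\r in {25/1.3,85/1.5,112/1,200/1.2,290/1.4}
      \fill (\a:\r) circle (.5mm);
    \node at (60:2.3) {$\theta$};
    \node at (135:2.3) {$\theta'$};
    \node at (25:2.4) {$b_\theta$};
  \end{tikzpicture}
  \caption{Two clear angles and the path $b_\theta$.\label{fig:rays}}
\end{figure}

\begin{defn}[Covers]\label{def:cover}
  Consider the pairs $(p,x)$, where $p\in\Sigma_k$ and $x$ is a
  function from the clear angles of $p$ to $G$ with
  $x(\theta')=x(\theta)v_{\theta,\theta'}$ whenever
  $\theta\leq\theta'\leq\theta+2\pi$.  Such a function is determined
  by one value, which is arbitrary, and the labels are locally
  constant.  The pairs thus form a covering space of $\Sigma_k$ with
  group $G$.  Fix a point $p_0$ and one of its labels $u=u_\theta$,
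  and let $R$ and $\Delta$ be as in Definition~\ref{def:ribbon}.  The
  condition that $x(\theta)\in R$ and $u_\theta=u_{x(\theta)}$ holds
  for all clear angles if it holds for one.  It defines an open and
  closed subset $\St$ of the cover that contains a point over $p_0$.
  On this subset $x(\theta+2\pi)=\Delta x(\theta)$.  For $y\in R$, let
  $U(\theta,y)$ be the open subset of $\St$ where $\theta$ is clear
  and $x(\theta)=y$.
\end{defn}

\begin{lem}[Intersections]\label{lem:intersect}
  For $\theta_0<\cdots<\theta_r<\theta_0+2\pi$ and $x_i\in R$, the
  intersection of the sets $U(\theta_i,x_i)$ is nonempty iff
  $x_0\leq\cdots\leq x_r\leq\Delta x_0$, and in this case it is weakly
  contractible.
\end{lem}

\begin{proof}
  The inequalities are necessary because the functions $x$ are
  nondecreasing.  When they hold, $L\cap A=P$ shows that
  \[ w=u_{x_0}(x_0^{-1}x_1)\cdots(x_{r-1}^{-1}x_r)(x_r^{-1}\Delta x_0) \]
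  is a minimal factorization with an elliptic first factor.  The
  intersection projects homeomorphically to the set of points in
  $\Sigma_k$ for which the $\theta_i$ are clear and \eqref{eq:fact} is
  this factorization.  This set is the increasing union, as
  $\varepsilon\to0$, of the open subsets where all nonzero punctures
  have modulus greater than $\varepsilon$.  Each of these is weakly
  contractible by Proposition~\ref{prop:blocks}, applied to the disc
  of radius $\varepsilon$ and the parts of the sectors outside it.
\end{proof}

\begin{lem}[Nerves]\label{lem:nerve}
  Let $(R,\varphi)$ be a periodic poset and let $Y$ be covered by open
  sets $U(\theta,x)$, with $\theta\in(0,\pi)$ and $x\in R$, such that
  those with the same angle are disjoint.  Suppose that for
  $\theta_0<\cdots<\theta_r$ the intersection of the $U(\theta_i,x_i)$
  is weakly contractible when $x_0\leq\cdots\leq x_r\leq\varphi x_0$
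  and empty otherwise.  Then $Y$ is weakly equivalent to
  $K(R,\varphi)$.
\end{lem}

\begin{proof}
  By the nerve theorem we can replace $Y$ by the nerve of the cover.
  Forgetting angles is a simplicial map from the nerve to
  $K(R,\varphi)$.  The preimage of a closed simplex $x_0<\cdots<x_r$
  is the order complex of the pairs $(\theta,x_i)$, where
  $(\theta,x_i)<(\theta',x_j)$ when $\theta<\theta'$ and $i\leq j$.
  Every finite subset of this poset has an upper bound, so it is
  contractible.  By Quillen's fiber lemma the map is a homotopy
  equivalence.
\end{proof}

\begin{thm}[Aspherical strata]\label{thm:strata}
  In the finite case and in the euclidean case, every stratum is
  aspherical.
\end{thm}

\begin{proof}
  By Lemmas~\ref{lem:intersect} and~\ref{lem:nerve}, $\St$ is weakly
  equivalent to the model complex of $u$, which is contractible by
  Proposition~\ref{prop:model}.  Thus the component of $\Sigma_k$
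  containing $p_0$ has a contractible covering space.
\end{proof}

\section{Fixed points and restrictions}

One group remains.  As Bessis does for its open stratum, we realize
the orbit space of $G_{31}$ as a fixed set inside the orbit space of
$E_8$.

\begin{prop}[The group $G_{31}$]\label{prop:31}
  Every stratum of $G_{31}$ is aspherical.
\end{prop}

\begin{proof}
  Let $W$ have type $E_8$, so that $h=30$ and $w^{15}=-1$.  We use the
  following facts from Springer theory, recalled in
  \cite[Section~1]{Bessis}.  The group $G_{31}$ is the centralizer of
  a regular element of order $4$, acting on its eigenspace $V'$.  Its
  hyperplanes are the intersections of $V'$ with those of $W$.  And
  $V'/G_{31}$ is identified with the set of points in $M=V/W$ fixed by
  the scalar $\sqrt{-1}$.  It follows that the strata of $G_{31}$ are
  the components of the fixed sets of this scalar in the spaces
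  $\Sigma_k$.

  Let $\rho_t$ be the action of the scalar $\exp(it/30)$, so that we
  want the fixed points of $\rho_{15\pi}$.  The map $\rho_t$ rotates
  the punctures through the angle $t$.  By continuity in $t$, the
  labels $u_{\theta+t}$ and $v_{\theta+t,\theta'+t}$ at $\rho_tp$ are
  the labels $u_\theta$ and $v_{\theta,\theta'}$ at $p$.  Choose a
  fixed point $p_0\in\Sigma_k$ and a point $(p_0,x_*)$ of the
  corresponding cover $\St$.  The labels of $p_0$ have period $15\pi$,
  so $x_*(\theta+15\pi)=g\,x_*(\theta)$ for some $g\in G$ that
  commutes with $u$.  Left multiplication by $g$ is an automorphism of
  the graph in Definition~\ref{def:ribbon}.  It sends one vertex of
  $R$ to another and hence preserves $R$.  The formula
  \[ \psi(p,x)=\bigl(\rho_{15\pi}p,\ \theta\mapsto g\,x(\theta-15\pi)\bigr) \]
  thus defines a lift of $\rho_{15\pi}$ to $\St$.  Its fixed set $Y$
  contains $(p_0,x_*)$, and it is open and closed in the preimage of
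  the fixed set of $\rho_{15\pi}$.  It is enough to prove that $Y$ is
  weakly contractible.

  Let $\varphi x=g\Delta^{-7}x$.  This is an order automorphism of $G$
  that preserves $R$, commutes with $\Delta$ and sends $x_*(\theta)$
  to $x_*(\theta+\pi)$.  Conjugation by $w^{15}$ fixes every simple
  element, so $w^{15}$ is central in $G$ and $\Delta^{-1}\varphi^2$ is
  left multiplication by $g^2u^{15}w^{-15}$.  Since this map fixes
  $x_*(\theta)$, we have $\varphi^2=\Delta$.  The set $R'=\{x\in R
  \mid x\leq\varphi x\}$ is therefore a periodic poset with
  automorphism $\varphi$.  It is closed under joins because $R=R_L$
  is, and so $K(R',\varphi)$ is contractible by Lemma~\ref{lem:morse}.

  The map $\psi$ sends $U(\theta,x)$ to $U(\theta+\pi,\varphi x)$, and
  $U(\theta+2\pi,\Delta x)=U(\theta,x)$.  For angles
  $0<\theta_0<\cdots<\theta_r<\pi$, the intersection of $Y$ with the
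  sets $U(\theta_i,x_i)$ is thus the fixed set of $\psi$ in the
  invariant set
  \[ \bigcap_i U(\theta_i,x_i)\cap U(\theta_i+\pi,\varphi x_i). \]
  By Lemma~\ref{lem:intersect} this set is nonempty iff
  $x_0\leq\cdots\leq x_r\leq\varphi x_0$, and these inequalities force
  every $x_i$ into $R'$.  In the proof of that lemma, choose opposite
  centers in opposite sectors.  Then $h_t$ commutes with the half
  turn, and its unique lift $H_t$ commutes with $\rho_{15\pi}$.  The
  center is thus a fixed point and the contractions restrict to the
  fixed set, which is nonempty and weakly contractible.  By
  Lemma~\ref{lem:nerve}, $Y$ is weakly equivalent to $K(R',\varphi)$.
\end{proof}

\begin{thm}[Restrictions are aspherical]\label{thm:main}
  Let $W$ be a finite complex reflection group or a euclidean Coxeter
  group.  For every flat $X$ of its complex reflection arrangement,
  the complement $X^\circ$ of the restricted arrangement is a
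  $K(\pi,1)$.
\end{thm}

\begin{proof}
  Theorem~\ref{thm:strata} and Proposition~\ref{prop:31} are the
  hypotheses of Proposition~\ref{prop:reduction}, so every stratum is
  aspherical.  By Definition~\ref{def:strata}, $X^\circ$ covers a
  stratum.
\end{proof}

\begin{rem}[Scope]
  Taking $X=V$ in the euclidean case gives another proof of the main
  theorem of \cite{PS}, in which their discrete Morse matchings are
  replaced by the map $\LL$.  In the finite case we rely on results of
  Bessis whose proofs use the classification.  The argument needs both
  a Coxeter element and polynomial coordinates on the orbit space.  It
  does not decide the question for arbitrary affine simplicial
  arrangements, or for the flats of other infinite Coxeter groups.
\end{rem}

\end{document}
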